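# Blow-up of all negative energy solutions of the 2D cubic Zakharov–Kuznetsov equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the mass-critical Zakharov–Kuznetsov equation
$$\partial_tu+\partial_{x_1}(\Delta u+u^3)=0,\qquad x\in\mathbb R^2 .$$
We prove that every $H^1$ solution with negative energy blows up in finite or infinite time. There is no assumption on the mass, the spatial decay or the symmetry of the data, and the result holds for all higher integer powers as well. It was known only for the cubic equation with mass slightly above that of the ground state. We also show that, at any mass, a blow-up which is almost monotone and faster than self-similar decomposes into solitary waves along a sequence of times.

Both results come from a rigidity theorem for compact solutions of arbitrary size. Its proof uses analytic continuation along the complex level curves of the dispersion relation. It needs no spectral property and no numerical computation.

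## 1. Introduction

### 1.1. Main results

Let $p\ge3$ be an integer. We consider real solutions of
$$\partial_tu+\partial_{x_1}(\Delta u+u^p)=0,\qquad x=(x_1,x_2)\in\mathbb R^2. \tag{1.1}$$
Each $u_0\in H^1$ generates a maximal solution $u\in C([0,T);H^1)$, and $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\uparrow T$ if $T<\infty$ [LP1, LP2, FLP]. The flow preserves
$$M(u)=\int u^2\qquad\text{and}\qquad E(u)=\frac12\int|\nabla u|^2-\frac1{p+1}\int u^{p+1}.$$
The equation is invariant under translations, under $x_2\mapsto-x_2$, and under $(t,x)\mapsto(-t,-x)$. The case of main interest is $p=3$, where the scaling $u\mapsto\lambda u(\lambda^3t,\lambda x)$ preserves the mass.

By a *solitary wave* we mean a nonzero $R\in H^1$ with $\Delta R+R^p=cR$ for some $c>0$. Then $R(x_1-ct,x_2)$ solves (1.1), and the Pohozaev identities read
$$\int R^{p+1}=\frac{p+1}2\,cM(R),\qquad E(R)=\frac{p-3}4\,cM(R). \tag{1.2}$$
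For $p=3$, the ground state $Q$ is the positive radial solitary wave with $c=1$.

**Definition 1.1.** A maximal solution on $[0,T)$, with $T\le\infty$, *blows up* if $\limsup_{t\uparrow T}\|\nabla u(t)\|_{L^2}=\infty$. A nonzero solution defined for all $t\in\mathbb R$ is *compact* if $\{u(t,\cdot+x(t)):t\in\mathbb R\}$ is relatively compact in $H^1$ for some function $x(t)$. Its *hull* is the set of all strong $H^1$ limits of sequences $u(t_n,\cdot+x_n)$.

The principal result is that the sign of the energy alone forces blow-up.

**Theorem 1.2.** *Let $p\ge3$, and let $u_0\in H^1(\mathbb R^2)$ satisfy $E(u_0)<0$. Then the solution of (1.1) blows up in finite or infinite time.*

*More precisely, for all $K,e_0>0$ there is $T_0<\infty$ such that no solution with $E(u)\le-e_0$ satisfies $\|u(t)\|_{H^1}\le K$ on a time interval of length $T_0$.*

The next result identifies the blow-up profile for the cubic equation, at any mass and any energy.

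**Theorem 1.3.** *Let $p=3$, and let $u$ blow up at time $T\le\infty$. Assume that*

(a) *$\|\nabla u(t')\|_{L^2}\le C\|\nabla u(t)\|_{L^2}$ for some $C$ and all $0\le t'\le t<T$;*

(b) *$T=\infty$, or $\limsup_{t\uparrow T}(T-t)^{1/3}\|\nabla u(t)\|_{L^2}=\infty$.*

*Then there are times $t_n\uparrow T$, an integer $J\ge1$, solitary waves $R_1,\dots,R_J$, and points $x_n^j$ with $|x_n^j-x_n^k|\to\infty$ for $j\ne k$, such that*
$$\Big\|\nabla\Big(\lambda_nu(t_n,\lambda_n\cdot)-\sum_{j=1}^JR_j(\cdot-x_n^j)\Big)\Big\|_{L^2}\to0,\qquad\lambda_n=\|\nabla u(t_n)\|_{L^2}^{-1}.$$
*Moreover, $\sum_jM(R_j)\le M(u)$.*

Both theorems are deduced from the following rigidity statement.

**Theorem 1.4.** *Let $p\ge3$, and let $u$ be a compact solution with $E(u)\le0$. Then the hull of $u$ contains a solitary wave. In particular, $p=3$ and $E(u)=0$. If in addition $M(u)<2M(Q)$, then $u=\pm Q(x_1-t,x_2)$ up to scaling and translations.*

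**Remark 1.5.** For $p=3$, every sufficiently large multiple of a nonzero $H^1$ function has negative energy. So does $(1+\varepsilon)R$, for every solitary wave $R$ and every $\varepsilon>0$. Hence all solitary waves of the cubic equation, including the sign-changing ones, are unstable by blow-up.

**Remark 1.6.** Theorem 1.2 does not decide whether $T$ is finite. When $T=\infty$, it shows that the norm exceeds any given level on every sufficiently long interval, but not that the norm tends to infinity. The perturbative works recalled below give these finer conclusions near $Q$. We do not obtain them for large data.

### 1.2. Related results

For the nonlinear Schrödinger equation, negative energy leads to blow-up through the variance identity of Glassey [Gl]. No convexity identity of this kind is known for (1.1) or for the generalized KdV equation. For the critical gKdV equation, Merle [Me] proved blow-up in finite or infinite time for negative energy data with mass slightly above that of the soliton. He used the Liouville theorem of Martel–Merle [MM]. The flow near the soliton was later classified by Martel–Merle–Raphaël [MMR].

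For (1.1) with $p=3$, Farah–Holmer–Roudenko–Yang [FHRY] proved that $\|\nabla u(t)\|_{L^2}\to\infty$ in finite or infinite time if $E(u_0)<0$ and $M(u_0)\le M(Q)+\alpha_0$, with $\alpha_0$ small. This is the earlier result closest to Theorem 1.2. Chen–Lan–Yuan [CLY], whose work is the starting point of this article, and Bozgan–Ghoul–Masmoudi–Yang [BGMY] classified the dynamics of data near $Q$ that decay on the right. For such data, negative energy gives finite time blow-up at an explicit rate. Bozgan [Bo] constructed solutions near $Q$ with every rate $(T-t)^{-\nu}$, $\nu>1/2$.

These works all linearize at $Q$. They rely on a coercivity property that is checked by computer; see also Holmer–Roudenko [HR2]. For larger data, blow-up was observed numerically and conjectured by Klein–Roudenko–Stoilov [KRS]. All the rates just mentioned satisfy (a) and (b), and so does the rate $(T-t)^{-1/2}$ suggested in [KRS].

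Liouville theorems for Zakharov–Kuznetsov equations were proved near the ground state by Côte–Muñoz–Pilod–Simpson [CMPS] and in [FHRY]. Faya–Figueroa–Muñoz–Poblete [FFMP] excluded breathers of a special, quasimonochromatic form. Theorem 1.4 uses the second dimension in an essential way. On the line, the cubic equation has negative energy breathers [AM], and their hull contains no solitary wave.

### 1.3. Comments on the proof

The reduction to compact solutions follows the method of Kenig–Merle [KM], which Holmer–Roudenko [HR1] used to prove unboundedness for Schrödinger equations. A compact solution with $E\le0$ moves to the right. The monotonicity argument of [MM, LM, CMPS] then shows that it decays exponentially.

The main step is to improve this decay. In suitable coordinates, and in a frame moving at the mean velocity $(c_1,c_2)$ of the solution, the dispersion relation is
$$P(\zeta)=\zeta_1^3+c_1\zeta_1+\zeta_2^3+c_2\zeta_2 .$$
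Exponential tails correspond to singularities of the Fourier transform on the complex curves $\{P=\tau\}$, $\tau\in\mathbb R$. A localized solution has no singularity at the real points of these curves. We show that the absence of singularities propagates along each curve.

This reaches all the points we need, with one exception. If $c_1=c_2$ and $\tau=0$, the curve splits into a line and a conic without real points. The conic carries the tail of a solitary wave. For a well chosen element of the hull, the singularity on the conic is a simple pole, and one time derivative removes it.

It follows that the solution, or its time derivative in the moving frame, decays faster than every exponential in one direction. A monotonicity formula shows that such a function cannot stay bounded away from zero in $L^2$. This produces a solitary wave in the hull.

Irreducibility of a complex characteristic variety is a classical tool for linear stationary problems; see Hörmander [Hö] and Kuchment–Vainberg [KV]. We adapt this idea to a nonlinear evolution whose center may wander. The propagation lemma is a form of Hartogs' extension argument. The monotonicity formula follows the logarithmic convexity method of Agmon–Nirenberg [AN] and Escauriaza–Kenig–Ponce–Vega [EKPV].

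### 1.4. Outline of the article

Section 2 collects standard tools. Section 3 constructs the center of a compact solution, proves decay, and selects the moving frame. Section 4 contains the analytic continuation, and Section 5 the monotonicity formula. Theorem 1.4 is proved in Section 6, and Theorems 1.2 and 1.3 in Section 7.

## 2. Preliminaries

### 2.1. Notation and conventions

We write $\langle\cdot,\cdot\rangle$ for the real $L^2$ product, $|a|_1=|a_1|+|a_2|$ and $|y|_\infty=\max(|y_1|,|y_2|)$. A function $\Gamma:\mathbb R\to[0,\infty)$ is *subexponential* if $\Gamma(s)\le C_\varepsilon e^{\varepsilon|s|}$ for every $\varepsilon>0$.

For $\zeta=\xi+ia\in\mathbb C^2$ we set
$$\widehat f(\zeta)=\int e^{-iy\cdot\zeta}f(y)\,dy,$$
which is the Fourier transform of $e^{a\cdot y}f$ at $\xi$. The tube over $\Omega\subset\mathbb R^2$ is $\mathcal T(\Omega)=\mathbb R^2+i\Omega$. We often use the interpolation inequality
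$$\|e^{\theta a\cdot y}f\|_{H^{(1-\theta)k}}\lesssim\|e^{a\cdot y}f\|_{L^2}^\theta\|f\|_{H^k}^{1-\theta},\qquad0<\theta<1. \tag{2.1}$$

### 2.2. The Cauchy problem and profiles

By [LP1, LP2, FLP], there is $\sigma_p<1$ such that (1.1) is locally well-posed in $H^\sigma$ for $\sigma>\sigma_p$. The existence time depends only on the norm of the data. The solution is unique among the functions in $C_tH^\sigma$ for which finitely many mixed Lebesgue norms of $u$ and its derivatives are finite. These norms are controlled by the norm of the data.

If $h(x)$ is smooth and bounded with bounded derivatives, $H^1$ solutions satisfy Kato's identity
$$\frac d{dt}\int u^2h=\int\Big(-|\nabla u|^2\partial_{x_1}h-2\partial_{x_1}u\,\nabla u\cdot\nabla h+u^2\partial_{x_1}\Delta h+\frac{2p}{p+1}u^{p+1}\partial_{x_1}h\Big). \tag{2.2}$$

Let $\mathcal B_K$ be the set of data whose solution exists and satisfies $\|u(t)\|_{H^1}\le K$ for all $t\in\mathbb R$. The inequality $\int|f|^{p+1}\lesssim\|f\|_{L^2}^2\|\nabla f\|_{L^2}^{p-1}$ gives constants $C_K,m_K>0$ such that, for $f\in\mathcal B_K\setminus\{0\}$,
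$$E(f)\ge-C_KM(f),\qquad\text{and}\qquad E(f)\le0\ \Longrightarrow\ M(f)\ge m_K. \tag{2.3}$$

**Lemma 2.1** (Weak limits). *Let $u_n$ be solutions on $[-T_n,T_n]$, with $T_n\to\infty$ and $\|u_n(t)\|_{H^1}\le K$. If $u_n(0)\rightharpoonup\phi$ in $H^1$, then $\phi\in\mathcal B_K$. Moreover $u_n(t)\rightharpoonup u(t)$ for all $t$, where $u$ is the solution with data $\phi$.*

*Proof.* The $u_n$ are uniformly Lipschitz in time with values in $H^{-2}$. So every subsequence has a further subsequence that converges to some $u$, weakly in $H^1$ at each time and strongly in $L^p_{\rm loc}$. The limit solves (1.1), is bounded by $K$ in $H^1$, and is Lipschitz in $H^{-2}$. It is therefore continuous in $H^\sigma$ for $\sigma_p<\sigma<1$. By lower semicontinuity of the mixed norms, it belongs to the uniqueness class. Hence it is the solution with data $\phi$, which is global by the blow-up criterion. ∎

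We also recall the profile decomposition in $H^1$; see [HK].

**Lemma 2.2** (Profiles). *Let $(f_n)$ be bounded in $H^1$. After extraction, there are a countable, possibly finite or empty, family of nonzero profiles $\phi^j$ and points $x_n^j$ such that $f_n(\cdot+x_n^j)\rightharpoonup\phi^j$ and $|x_n^j-x_n^k|\to\infty$ for $j\ne k$. The remainders $r_n^J=f_n-\sum_{j\le J}\phi^j(\cdot-x_n^j)$ satisfy*
$$\lim_{J}\limsup_{n}\|r_n^J\|_{L^{p+1}}=0,\qquad E(f_n)=\sum_{j\le J}E(\phi^j)+E(r_n^J)+o_n(1),$$
*and the same expansion holds for $M$.*

### 2.3. Symmetric variables

As in Grünrock–Herr [GH], we introduce
$$s=\frac t2,\qquad y_1=\frac{x_1+\sqrt3x_2}2,\qquad y_2=\frac{x_1-\sqrt3x_2}2 .$$
Write $\partial_k=\partial_{y_k}$ and $\partial_+=\partial_1+\partial_2=2\partial_{x_1}$. Then $\Delta_x=\partial_1^2-\partial_1\partial_2+\partial_2^2$, and (1.1) becomes
$$\partial_su+(\partial_1^3+\partial_2^3)u+\partial_+(u^p)=0. \tag{2.4}$$
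The reflection $x_2\mapsto-x_2$ exchanges $y_1$ and $y_2$.

For $\mathbf c=(c_1,c_2)\in\mathbb R^2$, the function $v(s,y)=u(s,y+\mathbf cs)$ satisfies
$$\partial_s\widehat v=iP\widehat v-i(\zeta_1+\zeta_2)\widehat{v^p},\qquad P(\zeta)=P_1(\zeta_1)+P_2(\zeta_2),\quad P_k(z)=z^3+c_kz. \tag{2.5}$$
We record that
$$\operatorname{Im}P_k(\zeta_k)=a_k(3\xi_k^2-a_k^2+c_k),\qquad\operatorname{Re}P_k'(\zeta_k)=3\xi_k^2-3a_k^2+c_k. \tag{2.6}$$

Let $U(r)$ be the Fourier multiplier $e^{irP(\xi)}$. If $a\in(0,\infty)^2$ and $r>0$, then $e^{irP}$ is bounded on the tube over the segment $[0,a]$. Shifting the contour and using (2.6) gives Kato's weighted smoothing estimate [Ka]: for $f\in L^2$ and $k,m\ge0$,
$$\|e^{a\cdot y}U(r)f\|_{H^{k+m}}\lesssim(1+r^{-m/2})e^{-\nu(a)r}\|e^{a\cdot y}f\|_{H^k},\qquad\nu(a)=\sum_{j=1,2}a_j(c_j-a_j^2). \tag{2.7}$$
The same bound holds for $U(-r)$ with the weight $e^{-a\cdot y}$.

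## 3. Modulation and decay estimates

In Sections 3–6, we fix a compact solution with $E\le0$. Its hull consists of the translates of a compact set $\mathcal K\subset H^1$, and all its elements have the same mass and energy. By continuous dependence, a solution starting in the hull is global and stays in the hull.

### 3.1. The center

Let $L>0$. For $\phi\in H^1\setminus\{0\}$, there is a unique $X(\phi)\in\mathbb R^2$ such that
$$\int\phi^2\tanh\frac{x_k-X_k(\phi)}L\,dx=0,\qquad k=1,2.$$
The map $X$ is continuous and commutes with translations. Hence the set $\mathcal H$ of elements of the hull with $X(\phi)=0$ is compact.

From now on $u$ denotes the solution with data $\phi\in\mathcal H$, and $\mathbf x(t)=X(u(t))$. The formula $\Theta_t\phi=u(t,\cdot+\mathbf x(t))$ defines a continuous flow on $\mathcal H$.

**Lemma 3.1** (Positive speed). *For $L$ large, there are $c_0>0$ and a continuous map $V:\mathcal H\to\mathbb R^2$ such that $\mathbf x'(t)=V(\Theta_t\phi)$ and $V_1\ge c_0$.*

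*Proof.* The implicit function theorem and (2.2) show that $\mathbf x$ is $C^1$ and that $\mathbf x'=V(\Theta_t\phi)$ with $V$ continuous. With $h=L\tanh(x_1/L)$, they give
$$V_1(\phi)=\frac{\int(j(\phi)h'+\phi^2h''')}{\int\phi^2h'},\qquad j(\phi)=\frac{2p}{p+1}\phi^{p+1}-3(\partial_{x_1}\phi)^2-(\partial_{x_2}\phi)^2 .$$
As $L\to\infty$, we have $X(\phi)/L\to0$ uniformly on $\mathcal K$, by tightness. Therefore $V_1(\phi)-M(\phi)^{-1}\int j(\phi)\to0$ uniformly on $\mathcal H$. Finally,
$$\int j(\phi)=-2pE(\phi)+(p-3)\|\partial_{x_1}\phi\|_{L^2}^2+(p-1)\|\partial_{x_2}\phi\|_{L^2}^2\ge2\|\partial_{x_2}\phi\|_{L^2}^2 .$$
The right side has a positive minimum on $\mathcal K$. ∎

We fix such an $L$. We write $\mathbf y(s)$ for the center in the variables of §2.3.

### 3.2. Exponential decay and regularity

**Lemma 3.2.** *There is $\delta>0$ such that, for all $\alpha\in\mathbb N^2$,*
$$|\partial_y^\alpha u(s,y)|\le C_\alpha e^{-2\delta|y-\mathbf y(s)|}\qquad\text{on }\mathbb R\times\mathbb R^2. \tag{3.1}$$

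*Proof.* **Step 1.** Decay in $L^2$. We work in the variables $(t,x)$. Let $n$ be a unit vector so close to $(1,0)$ that $n\cdot V\ge c_0/2$ on $\mathcal H$, and
$$n_1|q|^2+2q_1\,n\cdot q\ge\tfrac12|q|^2\qquad\text{for all }q\in\mathbb R^2 .$$
Let $\Psi(\rho)=(1+e^{-\gamma\rho})^{-1}$ with $\gamma=\sqrt{c_0/8}$. Then $|\Psi'''|\le\gamma^2\Psi'$ and $\Psi'\le\gamma e^{-\gamma|\rho|}$. For $r>0$ and $t\le t_0$, we evaluate $\Psi$ at
$$\rho=n\cdot(x-\mathbf x(t_0))-r+\frac{c_0}4(t_0-t)\ \le\ n\cdot(x-\mathbf x(t))-r-\frac{c_0}4(t_0-t).$$
By (2.2),
$$\frac d{dt}\int u^2\Psi\le-\int\Big(\frac12|\nabla u|^2+\frac{c_0}8u^2\Big)\Psi'+2\int|u|^{p+1}\Psi'.$$

Divide the plane into unit squares $I$. On each of them, $\sup_I\Psi'\lesssim\inf_I\Psi'$ and $\int_I|u|^{p+1}\lesssim\|u\|_{H^1(I)}^{p+1}$. By compactness, $\|u(t)\|_{H^1(I)}$ is uniformly small when $I$ is far from $\mathbf x(t)$. On those squares the negative term absorbs the nonlinear one. The remaining squares contribute at most $Ce^{-\gamma r-\gamma c_0(t_0-t)/4}$.

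Compactness also gives $\int u^2\Psi\to0$ as $t\to-\infty$. Integrating in time, we obtain
$$\int_{n\cdot(x-\mathbf x(t_0))>r}u^2(t_0)\lesssim e^{-\gamma r}.$$
The symmetry $(t,x)\mapsto(-t,-x)$ gives the same bound for $-n$. Using two independent vectors $n$, we conclude that $e^{\gamma'|y-\mathbf y(s)|}u(s)$ is bounded in $L^2$ for some $\gamma'>0$.

**Step 2.** Regularity. Suppose that $u(s)$ is bounded in $H^k$ for some $k\ge1$. Then $u^p$ is bounded in $H^{k'}$ for all $k'<k$. By Step 1 and Hölder's inequality, $u^p$ also decays exponentially in $L^2$. By (2.1), the functions $e^{\pm a\cdot(y-\mathbf y(s))}u^p(s)$ are bounded in $H^{k-1/4}$ for small $a\in(0,\infty)^2$.

Apply (2.7), with $\mathbf c=0$, to the Duhamel formula on $[s-1,s]$ and on $[s,s+1]$. In the integral term take $m=7/4$, so that $r^{-m/2}$ is integrable. Since $\mathbf y$ is Lipschitz, we find that $e^{\pm a\cdot(y-\mathbf y(s))}u(s)$ are bounded in $H^{k+1/2}$. Hence so is $u(s)$.

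By induction, $u$ is bounded in every $H^k$. Now (3.1) follows from Step 1, (2.1) and the Sobolev embedding. ∎

### 3.3. Choice of the moving frame

The center need not remain within a bounded distance of a uniform motion. We select an element of $\mathcal H$ for which a weaker property holds.

**Lemma 3.3.** *After exchanging $y_1$ and $y_2$ if necessary, there are $\phi\in\mathcal H$ and $\mathbf c\in\mathbb R^2$, with $c_2>0$, such that $d(s)=\mathbf y(s)-\mathbf cs$ satisfies one of the following.*

**Case I.** *We have $c_1<c_2$, and $d(s)=o(|s|)$ as $|s|\to\infty$.*

**Case II.** *We have $c_1=c_2$, and $d_1(s)\le0$ for all $s$. Moreover, for all $\varepsilon>0$ and $r\le s$,*
$$d_1(r)-d_1(s)\le\varepsilon(s-r)+C_\varepsilon,\qquad|(d_1-d_2)(r)-(d_1-d_2)(s)|\le\varepsilon(s-r)+C_\varepsilon. \tag{3.2}$$

*Proof.* By Lemma 3.1, $\mathbf y'(s)=g(\Theta_{2s}\phi)$, where $g:\mathcal H\to\mathbb R^2$ is continuous and $g_1+g_2>0$.

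Suppose that some ergodic invariant probability measure $\mu$ on $\mathcal H$ has $\int g_1\,d\mu\ne\int g_2\,d\mu$. Then Birkhoff's theorem gives Case I, with $\mathbf c=\int g\,d\mu$.

Otherwise $\int(g_1-g_2)\,d\mu=0$ for all invariant probability measures. Let $c_1=c_2>0$ be the minimum of $\int g_1\,d\mu$ over these measures. If a continuous function has nonpositive mean for every invariant measure, then its integral over any orbit segment of length $\ell$ is at most $\varepsilon\ell+C_\varepsilon$. Indeed, if this failed, a limit of time averages would be an invariant measure with positive mean. Applying this fact to $c_1-g_1$ and to $\pm(g_1-g_2)$ gives (3.2) for every $\phi\in\mathcal H$.

The minimum $c_1$ is attained at an ergodic measure. So there is $\phi_0\in\mathcal H$ whose function $d_1$ is $o(|s|)$. Let $s_n$ maximize $d_1(s)-|s|/n$ over $\mathbb R$. Then
$$d_1(s_n+s)-d_1(s_n)\le|s|/n\qquad\text{for all }s .$$
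Hence any limit point $\phi$ of $\Theta_{2s_n}\phi_0$ has $d_1\le0$. ∎

We fix this $\phi$ and this $\mathbf c$, and set $v(s,y)=u(s,y+\mathbf cs)$. Thus $v(s)$ is centered at $d(s)$. Define
$$\Pi=\{a\in\mathbb R^2:a_1+a_2>0\}.$$
Note that $a\cdot d=(a_1+a_2)d_1-a_2(d_1-d_2)$. In both cases, it follows that for $a\in\Pi$,
$$e^{a\cdot d(s)}\ \text{is subexponential}, \tag{3.3}$$
$$a\cdot(d(r)-d(s))\le\varepsilon(|r|+|s|)+C_{\varepsilon,a}\qquad\text{for }r\le s. \tag{3.4}$$
In Case II, one may replace $|r|+|s|$ by $s-r$ in (3.4).

### 3.4. Refined decay

Whenever $c_1>0$, we write $\kappa=\sqrt{c_1}$.

**Lemma 3.4.** *Assume $c_1>0$. For $0<\kappa'<\kappa$ and $\alpha\in\mathbb N^2$, the function*
$$s\mapsto\sup_ye^{\kappa'|y-d(s)|_\infty}|\partial_y^\alpha v(s,y)|$$
*is subexponential. In Case II it is bounded.*

*Proof.* Let $N_a(s)=\|e^{a\cdot(y-d(s))}v(s)\|_{L^2}$. Call $a$ *good* if $N_a$ is subexponential (Case I) or bounded (Case II). The good exponents form a convex set, which contains $\{|a|\le\delta\}$ by (3.1).

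We have $\nu(a)>0$ on $(0,\kappa)^2$. Using (2.7) and (3.4) for one small $a$ in this square, we see that $U(s-r)v(r)\to0$ in $L^2_{\rm loc}$ as $r\to-\infty$. Hence
$$v(s)=-\int_{-\infty}^sU(s-r)\partial_+v^p(r)\,dr\qquad\text{in }L^2_{\rm loc}.$$

Let $a\in(0,\kappa)^2$ be within distance $\delta$ of a good exponent $a'$. By (3.1), $\|e^{a\cdot(y-d(r))}v^p(r)\|_{L^2}\lesssim N_{a'}(r)$. So (2.7) gives
$$N_a(s)\lesssim\int_{-\infty}^s\big(1+(s-r)^{-1/2}\big)e^{-\nu(a)(s-r)}e^{a\cdot(d(r)-d(s))}N_{a'}(r)\,dr .$$
By (3.4), $a$ is good. After finitely many such steps, all of $(0,\kappa)^2$ is good.

Integrating from $+\infty$ instead, and using (3.4) with $r$ and $s$ exchanged, we find that $(-\kappa,0)^2$ is good. By convexity, every $a$ with $|a|_1<\kappa$ is good. The lemma now follows from (2.1), since $v$ is bounded in every $H^k$. ∎

## 4. Analytic continuation

### 4.1. Setting

Let $(w,W)$ be one of the two pairs
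$$(v,\ v^{p-1})\qquad\text{or}\qquad(\partial_sv,\ pv^{p-1}),$$
and let $F=Ww$. For both pairs, (2.5) and (3.1) give
$$\partial_s\widehat w=iP\widehat w-i(\zeta_1+\zeta_2)\widehat F,\qquad|\partial_y^\alpha w|+|\partial_y^\alpha W|\le C_\alpha e^{-2\delta|y-d(s)|}. \tag{4.1}$$
We attach two sets of exponents to the pair:

- $\mathcal E$ is the set of $a\in\Pi$ for which $\|e^{a\cdot y}w(s)\|_{L^2}$ is subexponential;
- $\Omega$ is the interior of the set of $a\in\Pi$ for which $\|e^{a\cdot y}F(s)\|_{L^1\cap L^2}$ is subexponential.

By Hölder's inequality, both sets are convex, and the bound on $F$ is uniform on compact subsets of $\Omega$. Let $\Pi_\delta=\Pi\cap\{|a|<\delta\}$. From (3.3) and (4.1),
$$\Pi_\delta\subset\mathcal E\cap\Omega,\qquad\mathcal E+\Pi_\delta\subset\Omega. \tag{4.2}$$
Since $p\ge3$, Lemma 3.4 and (3.3) also give
$$\Pi\cap\{|a|_1<3\kappa\}\subset\Omega\qquad\text{if }c_1>0. \tag{4.3}$$

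Let $\Sigma=\{\zeta\in\mathcal T(\Omega):\operatorname{Im}P(\zeta)=0\}$. On $\mathcal T(\Omega)\setminus\Sigma$ we define
$$f(s,\zeta)=-i(\zeta_1+\zeta_2)\int_0^{\pm\infty}e^{irP(\zeta)}\widehat F(s-r,\zeta)\,dr\qquad\text{if }\pm\operatorname{Im}P(\zeta)>0. \tag{4.4}$$
This function is holomorphic in $\zeta$, and its supremum over any compact set is subexponential. For fixed $\zeta$, it is the only subexponential solution of the differential equation in (4.1). Therefore $f=\widehat w$ on $\mathcal T(\Pi_\delta)\setminus\Sigma$.

We call a point of $\Sigma$ *removable* if it has a neighborhood to which every $f(s,\cdot)$ extends holomorphically, with a subexponential supremum. Since $\Sigma$ has empty interior, these extensions are unique and agree on overlaps. All points of $\Sigma\cap\mathcal T(\Pi_\delta)$ are removable, because $\widehat w$ is such an extension.

### 4.2. Propagation along level curves

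**Lemma 4.1.** *Let $\tau\in\mathbb R$. Consider a continuous path in $\mathcal T(\Omega)\cap\{P=\tau\}$ along which $\nabla P\ne0$. If one point of the path is removable, then all its points are.*

*Proof.* Removability is an open condition. So it suffices to show that a point $\zeta^0$ of the path is removable if it is a limit of removable points of $\{P=\tau\}$.

Choose holomorphic coordinates $(\omega,z)$ centered at $\zeta^0$, with $z=P-\tau$, on a bidisc $\{|\omega|<3,\ |z|<3r\}$. In these coordinates $\Sigma=\{\operatorname{Im}z=0\}$. There is a removable point $(\omega_1,0)$ with $|\omega_1|<1$. After decreasing $r$, we find a closed disc $B\subset\{|\omega|<1\}$ around $\omega_1$ such that $f$ extends, with a subexponential bound, to a neighborhood of $B\times\{|z|\le2r\}$.

For $0<\eta<r/2$, consider the Taylor series
$$\sum_{k\ge0}\beta_k(s,\omega)(z-i\eta)^k$$
of $f$ at $z=i\eta$. Its coefficients are holomorphic for $|\omega|<3$. By Cauchy's estimates, there is a subexponential function $\Gamma_\eta$ such that
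$$|\beta_k|\le\Gamma_\eta(s)(\eta/2)^{-k}\quad\text{for }|\omega|\le2,\qquad|\beta_k|\le\Gamma_\eta(s)r^{-k}\quad\text{for }\omega\in B.$$
The two-constants theorem gives $\theta\in(0,1)$, depending only on $B$, such that
$$|\beta_k|\le\Gamma_\eta(s)\big(r^\theta(\eta/2)^{1-\theta}\big)^{-k}\qquad\text{for }|\omega|\le1.$$

Fix $\eta$ so small that $r^\theta(\eta/2)^{1-\theta}\ge3\eta$. Then the series converges on $\{|\omega|<1,\ |z-i\eta|<2\eta\}$, which is a neighborhood of $\zeta^0$. Its sum is bounded there by $3\Gamma_\eta(s)$. The sum agrees with $f$ when $\omega\in B$. By the identity theorem, it agrees with $f$ on both sides of $\Sigma$. ∎

**Lemma 4.2.** *Assume $c_1>0$.*

(i) *For both pairs, the point $(i\kappa,\eta)$ is removable for every $\eta\in\mathbb R$, except possibly for $\eta=0$ in Case II.*

(ii) *In Case II, the point $(i\kappa,0)$ is removable for the pair with $w=\partial_sv$.*

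*Proof of* (i). Since $P_1(i\kappa)=0$, the point lies on $\{P=\tau\}$ with $\tau=P_2(\eta)$. By assumption, $c_1<c_2$ or $\tau\ne0$.

The critical values of $P_2$ are $\pm2i(c_2/3)^{3/2}$. Hence the real inverse of $P_2:\mathbb R\to\mathbb R$ extends to a holomorphic branch $G$ of $P_2^{-1}$ on the simply connected domain
$$\mathbb C\setminus\{i\ell:\ell\in\mathbb R,\ |\ell|\ge2(c_2/3)^{3/2}\}.$$
For $0<\sigma\le\kappa$ we have $P_1(i\sigma)=i(c_1\sigma-\sigma^3)$ and $0\le c_1\sigma-\sigma^3\le2(c_1/3)^{3/2}$. Thus the path
$$\zeta(\sigma)=\big(i\sigma,\ G(\tau-P_1(i\sigma))\big),\qquad0<\sigma\le\kappa,$$
is well defined. It lies on $\{P=\tau\}$, it satisfies $P_2'(\zeta_2)\ne0$, and $\zeta(\kappa)=(i\kappa,\eta)$.

Write $\zeta_2(\sigma)=\xi-ih$. By (2.6),
$$h(3\xi^2-h^2+c_2)=\sigma(c_1-\sigma^2).$$
We claim that $|h|<\sigma$ along the path. This is true at $\sigma=\kappa$, where $h=0$. Let $\sigma<\kappa$.

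- If $h=-\sigma$, then $3\xi^2+c_1+c_2=2\sigma^2<2c_1$, which is impossible.
- If $h=\sigma$, then $3\xi^2+c_2=c_1$. This forces $c_1=c_2$ and $\zeta_2=-\zeta_1$. Hence $\tau=0$, which is the excluded case.

The claim follows by continuity. It shows that $\operatorname{Im}\zeta(\sigma)\in\Pi$ and $|\operatorname{Im}\zeta(\sigma)|_1<2\sigma$. So the path stays in $\mathcal T(\Omega)$ by (4.3), and it enters $\mathcal T(\Pi_\delta)$ for small $\sigma$. Lemma 4.1 applies.

*Proof of* (ii). Let $f$ be the function (4.4) for the pair with $w=v$. Since $P_1'(i\kappa)=-2c_1\ne0$, we may use $(z,\zeta_2)$, with $z=P$, as coordinates near $(i\kappa,0)$. Take a small bidisc $\{|z|<r,\ |\zeta_2|<r'\}$ with $r<P_2(r')$.

For real $\tau$ with $0<|\tau|<r$, the disc $\{z=\tau\}$ contains the point $(i\kappa,G(\tau))$. By (i) and Lemma 4.1, all points of this disc are removable. Hence $f$ is holomorphic for $z\ne0$, with subexponential bounds on compact sets. Write its Laurent series as
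$$f=\sum_{k\in\mathbb Z}\beta_k(s,\zeta_2)z^k .$$

Let $\zeta_2$ be real. By Lemma 3.4 and the inequality $d_1\le0$,
$$|\widehat{v^p}(s,\zeta)|\lesssim e^{a_1d_1(s)}\le1\qquad\text{for all }s.$$
So (4.4) gives $|f|\lesssim|\operatorname{Im}z|^{-1}$. On the circle $|z|=\varrho$ we have $|z^2-\varrho^2|=2\varrho|\operatorname{Im}z|$. Therefore, for $k\ge0$,
$$\beta_{-k-2}-\varrho^2\beta_{-k}=\frac1{2\pi i}\oint_{|z|=\varrho}z^{k-1}(z^2-\varrho^2)f\,dz=O(\varrho^{k+1}).$$
Letting $\varrho\to0$ gives $\beta_{-k-2}=0$ for real $\zeta_2$. By the identity theorem, this holds for all $\zeta_2$.

Thus $Pf$ is holomorphic near $(i\kappa,0)$, and it is subexponential there by the maximum principle. An integration by parts shows that the function (4.4) for $w=\partial_sv$ equals $iPf-i(\zeta_1+\zeta_2)\widehat{v^p}$. This proves (ii). ∎

### 4.3. Superexponential decay

From now on we take
$$w=v\quad\text{in Case I},\qquad w=\partial_sv\quad\text{in Case II}. \tag{4.5}$$
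With this choice, all the points $(i\kappa,\eta)$, $\eta\in\mathbb R$, are removable when $c_1>0$.

**Lemma 4.3.** *Let $A,b>0$ satisfy $3b^2<c_2$ and $(0,A]\times[0,b]\subset\Omega$. Then the open rectangle $\mathcal R=(0,A)\times(0,b)$ is contained in $\mathcal E$.*

*Proof.* **Step 1.** Every $\zeta\in\Sigma\cap\mathcal T(\mathcal R)$ is removable. Let $\tau=P(\zeta)$. We join $\zeta$ to a removable point by a path in $\{P=\tau\}$ lying over $(0,A]\times[0,b]$. Over this rectangle $\operatorname{Re}P_2'>0$ by (2.6), so Lemma 4.1 will apply.

By (2.6), $m:=\operatorname{Im}P_2(\zeta_2)>0$, and $\operatorname{Im}P_1(\zeta_1)=-m$. Starting from $\zeta$, solve
$$\frac{d\zeta_1}{d\ell}=\frac i{P_1'(\zeta_1)},\qquad\frac{d\zeta_2}{d\ell}=-\frac i{P_2'(\zeta_2)},\qquad0\le\ell<m.$$
Along the solution, $P_1$ changes by $i\ell$ and $P_2$ changes by $-i\ell$. So $P=\tau$ and the solution stays bounded. Also $\operatorname{Im}P_1<0<\operatorname{Im}P_2$, so $a_1$ and $a_2$ stay positive.

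By (2.6), the inequality $\operatorname{Im}P_1<0$ implies $\operatorname{Re}P_1'<-2a_1^2$. Hence
$$\frac{da_1}{d\ell}=\operatorname{Re}\frac1{P_1'}<0,\qquad\frac{da_2}{d\ell}=-\operatorname{Re}\frac1{P_2'}<0 .$$
The solution therefore exists on $[0,m)$ and remains over $\mathcal R$. It has a limit as $\ell\to m$, because its cluster set is connected and finite. At the limit, $\operatorname{Im}P_1=\operatorname{Im}P_2=0$, and so $a_2=0$.

If $a_1=0$ at the limit, the path has already entered $\mathcal T(\Pi_\delta)$ and we are done. Otherwise $\zeta_1$ lies on the curve
$$a_1=\sqrt{3\xi_1^2+c_1},$$
on which $P_1$ is real. Move $\zeta_1$ along this curve so that $|\xi_1|$ and $a_1$ decrease. Let $\zeta_2$ be the real solution of $P_2(\zeta_2)=\tau-P_1(\zeta_1)$. If $c_1\le0$, the path enters $\mathcal T(\Pi_\delta)$. If $c_1>0$, it reaches a point $(i\kappa,\eta)$ with $\eta$ real. In both cases we arrive at a removable point.

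**Step 2.** Return to physical space. By Step 1, $f(s,\cdot)$ extends holomorphically to $\mathcal T(\mathcal R)$, with subexponential bounds on compact sets. Let $a$ range over a compact subset of $\mathcal R$. By (2.6), there are $\xi_0,\nu_0>0$ such that $\operatorname{Im}P\ge2\nu_0(1+|\xi|^2)$ for $|\xi|\ge\xi_0$. For such $\xi$, (4.4) gives
$$|f(s,\zeta)|\lesssim\int_0^\infty r^{-1/2}e^{-\nu_0r}|\widehat F(s-r,\zeta)|\,dr .$$
By Minkowski's inequality and Plancherel's theorem, $\|f(s,\cdot+ia)\|_{L^2}$ is subexponential, locally uniformly in $a\in\mathcal R$.

By the Paley–Wiener theorem for tubes [SW, Ch. III, §2], there is a single function $\widetilde f(s,y)$ such that $f(s,\cdot+ia)$ is the Fourier transform of $e^{a\cdot y}\widetilde f(s)$ for every $a\in\mathcal R$. Taking $a\in\mathcal R\cap\Pi_\delta$ shows that $\widetilde f=w$. Hence $\mathcal R\subset\mathcal E$. ∎

**Proposition 4.4.** *For every $A\ge\delta/2$, the exponent $(A,-\delta/4)$ lies in the interior of $\mathcal E$.*

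*Proof.* Let $A^*=\sup\{A:(A,0)\in\Omega\}$, and let $0<A<A^*$. The set $\Omega$ is open, convex and contains $\Pi_\delta$. So it contains $(0,A]\times[0,b]$ for some small $b>0$. By Lemma 4.3,
$$(0,A)\times(0,b)\subset\mathcal E. \tag{4.6}$$

Suppose that $A^*<\infty$. By (4.6), $(A^*-\delta/2,\varepsilon)\in\mathcal E$ for small $\varepsilon>0$. Also $(\delta/2,-\varepsilon)\in\Pi_\delta$. By (4.2), $(A^*,0)$ belongs to the open set $\Omega$, which contradicts the definition of $A^*$.

Hence $A^*=\infty$. By (4.6), the closure of the convex set $\mathcal E$ contains the half-line $(0,\infty)\times\{0\}$. So the interior of $\mathcal E$ is stable under translation by $(\ell,0)$ for $\ell\ge0$. This interior contains $(\delta/2,-\delta/4)\in\Pi_\delta$, and the proposition follows. ∎

## 5. Monotonicity formula

**Proposition 5.1.** *The function $w$ in (4.5) satisfies $\inf_s\|w(s)\|_{L^2}=0$.*

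*Proof.* Assume that the infimum is positive. Let $A$ be a large parameter. In this proof, implicit constants do not depend on $A$ or $s$.

**Step 1.** The weight. We return to the fixed frame by setting $\widetilde w(s,y)=w(s,y-\mathbf cs)$, and likewise for $\widetilde W$. Then
$$\partial_s\widetilde w+(\partial_1^3+\partial_2^3)\widetilde w+\partial_+(\widetilde W\widetilde w)=0 .$$
Define
$$\theta=\sqrt{\frac\delta{4A}},\qquad n=(1,-\theta^2),\qquad\rho=n\cdot(y-\mathbf y(s)),\qquad\chi(\rho)=\log(1+e^{-\delta\rho}),$$
and
$$\varphi=An\cdot(y-\mathbf cs)+\chi(\rho)=An\cdot d(s)+A\rho+\chi(\rho),\qquad\psi=e^\varphi\widetilde w .$$
We have $-\delta<\chi'<0$ and $\chi''\sim e^{-\delta|\rho|}$. Moreover $|\chi^{(k)}|\lesssim\chi''$ for $k\ge2$. By (4.1), $|\widetilde W|+|\nabla\widetilde W|\lesssim\chi''$.

The exponent $An=(A,-\delta/4)$ is interior to $\mathcal E$ by Proposition 4.4. Also
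$$e^\varphi\le2e^{An\cdot(y-\mathbf cs)}+2e^{An\cdot d(s)}.$$
Together with (3.3), this shows that
$$H(s):=\|\psi(s)\|_{L^2}^2\quad\text{is positive and subexponential}. \tag{5.1}$$
Since $An$ is an interior exponent, (2.1) and the equation show that $\psi$ is $C^1$ in $s$ with values in every $H^k$. This justifies the computations below.

Write $\varphi_k=\partial_k\varphi=(A+\chi')n_k$. Let
$$D_k=\partial_k-\varphi_k,\qquad\mathcal L=-D_1^3-D_2^3 .$$
The operators $D_1$ and $D_2$ commute. We have $\partial_s\psi=\mathcal S\psi+\mathcal A\psi+\mathcal G$, where
$$\mathcal S=\frac{\mathcal L+\mathcal L^*}2-An\cdot\mathbf c,\qquad\mathcal A=\frac{\mathcal L-\mathcal L^*}2,\qquad\mathcal G=-(n\cdot\mathbf y')\chi'\psi-(D_1+D_2)(\widetilde W\psi).$$
Explicitly,
$$\mathcal S\psi=\sum_k\big(3\partial_k(\varphi_k\partial_k\psi)+(\varphi_k^3+\partial_k^3\varphi)\psi\big)-An\cdot\mathbf c\,\psi .$$
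Finally, set
$$\|g\|_*^2=\int\chi''(\rho)g^2,\qquad\mathcal Q=\|\nabla\psi\|_*^2+A^2\|\psi\|_*^2 .$$

**Step 2.** Error terms. By our assumption and (4.1), there is $r_0$, independent of $s$ and $A$, such that $\{|\rho|\le r_0\}$ carries at least half of $\int\widetilde w^2$. For fixed $s$, the weight $\varphi$ is an increasing function of $\rho$. Hence
$$\int_{\rho<-r_0}\psi^2\le\int_{|\rho|\le r_0}\psi^2\lesssim\|\psi\|_*^2 .$$
On $\{\rho\ge-r_0\}$ we have $|\chi'|\lesssim\chi''$. Therefore $\int|\chi'|\psi^2\lesssim\|\psi\|_*^2$.

Recall that $\mathbf y'$ is bounded. Using the bound on $\widetilde W$, and one integration by parts for the second and third estimates, we obtain
$$\|\mathcal G\|_{L^2}^2\lesssim\mathcal Q,\qquad|\langle\mathcal G,\psi\rangle|\lesssim A\|\psi\|_*^2,\qquad|\langle(\partial_s\mathcal S)\psi,\psi\rangle|\lesssim\mathcal Q. \tag{5.2}$$

**Step 3.** The commutator. We claim that, for $A$ large,
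$$\langle\mathcal S\psi,\mathcal A\psi\rangle\gtrsim A\mathcal Q. \tag{5.3}$$
We start from
$$4\langle\mathcal S\psi,\mathcal A\psi\rangle=\|\mathcal L\psi\|_{L^2}^2-\|\mathcal L^*\psi\|_{L^2}^2=\sum_{j,k}\big\langle[(D_j^*)^3,D_k^3]\psi,\psi\big\rangle .$$
For any function $h$ of $\rho$,
$$[D_j^*,D_k]=2n_jn_k\chi'',\qquad[D_k,h]=n_kh',\qquad[D_j^*,h]=-n_jh'.$$

Use these rules to move every $D_j^*$ to the left and every $D_k$ to the right. Each commutator that removes a factor $D_j^*$ produces a factor $n_j$. Each one that removes a factor $D_k$ produces a factor $n_k$. Every resulting term involves at least one commutator $[D_j^*,D_k]$. Thus
$$[(D_j^*)^3,D_k^3]=\sum_{l,m=1}^3n_j^ln_k^m\,(D_j^*)^{3-l}\,h_{lm}(\rho)\,D_k^{3-m}.$$
Here $h_{11}=18\chi''$. The $h_{lm}$ are polynomials in $\chi'',\dots,\chi^{(6)}$ without constant term, and they do not depend on $j$, $k$ or $A$. In particular, $|h_{lm}|\lesssim\chi''$.

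Let $L_m=\sum_kn_k^mD_k^{3-m}$. Since $\|L_2\psi\|_*^2+\|L_3\psi\|_*^2\lesssim\mathcal Q$, we get
$$4\langle\mathcal S\psi,\mathcal A\psi\rangle=\sum_{l,m}\int h_{lm}\,L_l\psi\,L_m\psi\ge17\|L_1\psi\|_*^2-C\mathcal Q. \tag{5.4}$$

Because $n_2<0$, the operator $L_1$ factors into real first order operators:
$$L_1=D_1^2-\theta^2D_2^2=Z_+Z_-=Z_-Z_+,\qquad Z_\pm=D_1\pm\theta D_2 .$$
For $A$ large, an integration by parts gives
$$-\int\chi''g\,Z_\pm g=(1\mp\theta^3)\int\Big((A+\chi')\chi''+\frac12\chi'''\Big)g^2\ge\frac A2\|g\|_*^2 .$$
So $\|Z_\pm g\|_*\ge\frac A2\|g\|_*$. Applying this twice, for both orders of the factors,
$$\|L_1\psi\|_*\ge\frac A2\|Z_\pm\psi\|_*\ge\frac{A^2}4\|\psi\|_* .$$
It follows that
$$A\|\psi\|_*+\|D_1\psi\|_*+\theta\|D_2\psi\|_*\lesssim A^{-1}\|L_1\psi\|_* .$$
Hence $\|L_1\psi\|_*^2\gtrsim A^2\theta^2\mathcal Q\gtrsim A\mathcal Q$. With (5.4), this proves (5.3).

**Step 4.** Conclusion. Let $\mathcal N=\langle\mathcal S\psi,\psi\rangle/H$. Differentiating gives
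$$H\mathcal N'=\langle(\partial_s\mathcal S)\psi,\psi\rangle+2\langle\mathcal S\psi,\mathcal A\psi\rangle+2\|(\mathcal S-\mathcal N)\psi\|_{L^2}^2+2\langle(\mathcal S-\mathcal N)\psi,\mathcal G\rangle .$$
The sum of the last two terms is at least $-\frac12\|\mathcal G\|_{L^2}^2$. By (5.2) and (5.3), we can fix $A$ so large that
$$H\mathcal N'\ge\mathcal Q>0 .$$
Moreover,
$$\tfrac12(\log H)'=\mathcal N+q,\qquad q=\langle\mathcal G,\psi\rangle/H .$$
By (5.2), $q$ is bounded and $|q|\lesssim\mathcal N'$.

Since $\mathcal N$ is strictly increasing, either $\mathcal N(+\infty)>0$ or $\mathcal N(-\infty)<0$. Consider the first alternative. If $\mathcal N(+\infty)$ is finite, then $q$ is integrable near $+\infty$. If it is infinite, we use that $q$ is bounded. Either way, $H$ grows at least exponentially as $s\to+\infty$. In the second alternative, the same argument gives exponential growth as $s\to-\infty$. Both contradict (5.1). ∎

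## 6. End of the proof of Theorem 1.4

In Case I we have $w=v$, whose $L^2$ norm is a positive constant. This contradicts Proposition 5.1. So Case II holds, and
$$w=\partial_sv=-2\partial_{x_1}(\Delta_xv-c_1v+v^p).$$
By Proposition 5.1, $\|w(s_n)\|_{L^2}\to0$ along some sequence $s_n$. After extraction, $\Theta_{2s_n}\phi$ converges in $H^1$ to some $R\in\mathcal H$. Then
$$\partial_{x_1}(\Delta R-c_1R+R^p)=0 .$$
The expression in parentheses belongs to $H^{-1}$, so it vanishes. Thus $R$ is a solitary wave in the hull. Since $E(R)\le0$, (1.2) gives $p=3$ and $E(R)=0$.

Now assume that $M(R)<2M(Q)$, and rescale so that $c_1=1$. Suppose that $R$ changes sign, and let $R_\pm$ be its positive and negative parts. Testing the equation with $R_\pm$ gives
$$\int R_\pm^4=\|\nabla R_\pm\|_{L^2}^2+M(R_\pm).$$
The sharp Gagliardo–Nirenberg inequality [We] then yields
$$\int R_\pm^4\le\frac{2M(R_\pm)\|\nabla R_\pm\|_{L^2}^2}{M(Q)}\le\frac1{2M(Q)}\Big(\int R_\pm^4\Big)^2 .$$
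So $\int R_\pm^4\ge2M(Q)$. By (1.2), $M(R)=\frac12\int R^4\ge2M(Q)$, a contradiction.

Hence $R$ has one sign, and it is a translate of $\pm Q$ by [GNN, Kw]. The original compact solution therefore has mass $M(Q)$ and zero energy. Its initial value optimizes the Gagliardo–Nirenberg inequality, so it equals $\pm Q$ up to scaling and translation. ∎

## 7. End of the proof of Theorems 1.2 and 1.3

### 7.1. Proof of Theorem 1.2

The first assertion follows from the second and the blow-up criterion. Suppose that the second fails for some $K$ and $e_0$. Then there are solutions $u_n$ on $[-n,n]$ with $\|u_n(t)\|_{H^1}\le K$ and $E(u_n)\le-e_0$.

By Lemma 2.1, the profiles of $u_n(0)$ belong to $\mathcal B_K$. By Lemma 2.2, one of them has negative energy. In view of (2.3),
$$\mu:=\sup_{f\in\mathcal B_K\setminus\{0\}}\frac{-E(f)}{M(f)}\in(0,\infty).$$
The functional $E_\mu=E+\mu M$ is nonnegative on $\mathcal B_K$. Let
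$$\mathcal Z=\{f\in\mathcal B_K\setminus\{0\}:E_\mu(f)=0\}.$$
This set is invariant under the flow, and its elements have mass at least $m_K$.

Consider any sequence $f_n\in\mathcal B_K$ with $E_\mu(f_n)\to0$. Its profiles lie in $\mathcal B_K$, and Lemma 2.2 gives
$$\sum_{j\le J}E_\mu(\phi^j)+\frac12\|\nabla r_n^J\|_{L^2}^2+\mu M(r_n^J)\le\|r_n^J\|_{L^{p+1}}^{p+1}+o_n(1).$$
Hence all the profiles belong to $\mathcal Z$. There are finitely many of them, and the final remainder tends to zero in $H^1$.

Apply this first to a maximizing sequence for $\mu$. Its masses are at least $m_K$, so it has a profile. Thus $\mathcal Z\ne\emptyset$.

Choose $f\in\mathcal Z$ with $M(f)<2\inf_{\mathcal Z}M$, and let $u$ be its solution. For any times $t_n$, the same argument applies to $u(t_n)$. By the choice of $f$, there is exactly one profile. So a subsequence converges in $H^1$ up to translations. Centering $u(t)$ at the point $X(u(t))$ of §3.1, we see that $u$ is compact. But $E(u)=-\mu M(u)<0$, which contradicts Theorem 1.4. ∎

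### 7.2. Proof of Theorem 1.3

**Step 1.** Rescaling. For large $n$, let $\tau_n$ be the first time at which $\|\nabla u\|_{L^2}=2^n$. Suppose that $8^n(\tau_{n+1}-\tau_n)$ were bounded. Then $T<\infty$ and $T-\tau_n\lesssim8^{-n}$, which contradicts (b). So this quantity tends to infinity along a subsequence.

Along that subsequence, rescale $u|_{[\tau_n,\tau_{n+1}]}$ with $\lambda=2^{-n}$ and translate in time. By (a), we obtain solutions $u_n$ on $[-T_n,T_n]$, with $T_n\to\infty$, such that
$$C^{-1}\le\|\nabla u_n(t)\|_{L^2}\le2,\qquad M(u_n)=M(u),\qquad E(u_n)=4^{-n}E(u)\to0. \tag{7.1}$$
Let $K$ bound their $H^1$ norms.

**Step 2.** Configurations. By Theorem 1.2, $E\ge0$ on $\mathcal B_K$. Lemma 2.2 and (2.3) therefore give the following fact.

$(\ast)$ *If $E(f_n)\to0$ and all profiles of the bounded sequence $(f_n)$ lie in $\mathcal B_K$, then they have zero energy and are finite in number. The gradient of the final remainder tends to zero in $L^2$.*

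A *configuration* is the list $(\phi^1,\dots,\phi^J)$ of profiles of a sequence $u_{n_k}(t_k)$, where $n_k\to\infty$ and $T_{n_k}-|t_k|\to\infty$. By Lemma 2.1, $(\ast)$ applies to such a sequence. By (7.1), the total mass of a configuration is at most $M(u)$, and $1\le J\le M(u)/m_K$. The set of configurations has two stability properties.

First, let $u^j$ be the solution with data $\phi^j$. Then $(u^1(t),\dots,u^J(t))$ is a configuration for every $t$. Indeed, by Lemma 2.1, $u^j(t)$ is the weak limit of $u_{n_k}(t_k+t)$ along the same translations as $\phi^j$. There is no further profile, because flowing it back by Lemma 2.1 would give a further profile of $u_{n_k}(t_k)$.

Second, let $(\phi_m^1,\dots,\phi_m^J)$ be a sequence of configurations. Then $(\ast)$ applies to each sequence $(\phi_m^j)_m$. After extraction, the profiles of these $J$ sequences together form a configuration. To see this, choose one term from a sequence defining the $m$-th configuration. Take it so far out that:

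- $n_k$ and $T_{n_k}-|t_k|$ exceed $m$;
- the gradient of its remainder has norm at most $1/m$;
- the distances between its $J$ centers exceed $m$ plus twice the largest translation in the decompositions of the $\phi_m^j$.

The resulting diagonal sequence has the stated profiles.

**Step 3.** Extremal configurations. By the second property, some configuration has minimal total mass. Among those, choose one with the largest $J$. We call such configurations *extremal*.

Let $(\phi^1,\dots,\phi^J)$ be extremal, and let $(t_m)$ be any sequence of times. The profiles of the sequences $u^j(t_m)$ form a configuration. By minimality, no mass is lost, so each sequence has at least one profile. By maximality of $J$, each has exactly one. Hence, after extraction and translation, each $u^j(t_m)$ converges in $H^1$, and the limits form an extremal configuration. In particular, every $u^j$ is a compact solution with zero energy.

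By Theorem 1.4, we can choose $(t_m)$ so that the limit of $u^1(t_m)$ is a solitary wave. This gives an extremal configuration whose first member is a solitary wave. Now repeat the argument with the second member. The first member is only translated by the flow, so it remains a solitary wave.

After $J$ steps we have a configuration consisting of solitary waves. By $(\ast)$, this is the required decomposition with the scales $2^{-n}$. By (7.1), the ratio of these scales to $\|\nabla u\|_{L^2}^{-1}$ at the corresponding times converges, after extraction, to a positive number. A fixed rescaling of the $R_j$ completes the proof. ∎
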